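# The multiple Haefliger–Wu invariant is complete for almost embeddings in dimension four and for link homotopy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The van Kampen obstruction is incomplete for 2-complexes in $\mathbb R^4$, even for almost embeddings. We prove that the higher configuration spaces supply all the missing obstructions. A finite 2-complex almost embeds in a 4-manifold if and only if its deleted powers admit equivariant maps to the configuration spaces of the manifold, commuting with projections up to coherent homotopy. It follows that the Arone–Krushkal tower of a 2-polyhedron detects exactly quasi-embeddability. We also obtain a homotopy-theoretic criterion for making any number of 2-spheres disjoint in any 4-manifold. From a relative version we deduce *Koschorke's conjecture*: two $n$-component links in $\mathbb R^3$ are link homotopic if and only if they induce homotopic maps from the $n$-torus to the configuration space of $n$ points.

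## 1. Main results

**Motivation.**

For a manifold or a polyhedron $X$, let $\widetilde X^r$ be the space of ordered $r$-tuples of distinct points of $X$. An embedding $f:N\to\mathbb R^m$ induces $S_r$-equivariant maps $\widetilde N^r\to\widetilde{\mathbb R^m}{}^r$. Their equivariant homotopy classes form the *multiple Haefliger–Wu invariant* $\alpha_\infty(f)$.

Viro and others conjectured that this invariant classifies PL embeddings of connected manifolds in codimension at least 3. A. Skopenkov disproved the conjecture [Sk06]. His example rests on the fact that $\alpha_\infty$ does not notice self-intersections confined to a ball.

So one should ask whether configuration spaces see everything else: *do they give complete information once such local self-intersections are allowed?* We answer affirmatively in the two classical cases of codimension two, namely 2-complexes in 4-manifolds and links in 3-space. In both cases pairs of points are known to be insufficient.

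**Informal description of main results.**

Main Theorem 1.2 says that a coherent system of maps of configuration spaces, from a 2-complex to a 4-manifold, always comes from an almost embedding. There is no restriction on the fundamental group of the manifold. Main Theorem 1.5 says that for classical links $\alpha_\infty$ is a complete invariant of link homotopy.

In the proof we add simplices one at a time. The next triangle is given as a disk in a *formal complement* of the previous simplices. This is a function space containing the actual complement. We show that the disk can be pushed into the actual complement, after introducing permitted intersections among the previous simplices.

**Plan of the paper and notation.**

In §2 we deduce the main results from the Complement Theorem 2.3. In §3 we decompose the formal complement into layers. In §4 we represent homotopy classes of the layers geometrically. The Complement Theorem is proved in §5.

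Complexes are finite and simplicial, and $I=[0,1]$. From now on $X$ is a connected PL (equivalently, smooth) 4-manifold, possibly non-compact or with boundary.

**Almost embeddings of 2-complexes.**

A *pattern* on a complex $K$ is a symmetric relation $\perp$ on its closed simplices such that $\sigma\perp\tau$ implies both $\sigma\cap\tau=\emptyset$ and $\sigma'\perp\tau'$ for all faces $\sigma'\subset\sigma$, $\tau'\subset\tau$. A map $f:K\to X$ is *admissible* if $f\sigma\cap f\tau=\emptyset$ whenever $\sigma\perp\tau$. There are two main examples.

- If $\perp$ means "disjoint", admissible maps are called *almost embeddings*.
- If $\perp$ means "in different components", they are called *link maps*.

For a complex with a pattern, $\widetilde K^r$ denotes the union of the products $\sigma_1\times\dots\times\sigma_r$ with $\sigma_i\perp\sigma_j$ for all $i\ne j$.

**Classical Theorem 1.1.** *Let $\perp$ mean "disjoint".*

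*(a)* (van Kampen, Shapiro, Wu; see [FKT94]) *For $n\ge3$, an $n$-complex $K$ embeds in $\mathbb R^{2n}$ if and only if there is an equivariant map $\widetilde K^2\to S^{2n-1}$.*

*(b)* [FKT94] *There is a 2-complex which has such a map but does not almost embed in $\mathbb R^4$.*

A **formal map** $K\to X$ is a collection of continuous maps $\widetilde K^r\times I^{r-1}\to X$, $r\ge1$, written
$$F(x_1;\,t_2x_2,\dots,t_rx_r),$$
with the following two properties.

1. The value does not change if the entries $t_ix_i$ are permuted, or if an entry with $t_i=0$ is erased.
2. $F(x;\,1y,t_3x_3,\dots,t_rx_r)\ne F(y;\,1x,t_3x_3,\dots,t_rx_r)$.

Setting all the weights $t_i$ equal to 1 gives equivariant maps $\widetilde K^r\to\widetilde X^r$. Varying the weights gives coherent homotopies, up to which these maps commute with forgetting points. We identify an admissible map $f$ with the formal map $F(x;\dots)=f(x)$.

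**Main Theorem 1.2.** *Let $K$ be a complex of dimension at most 2 with a pattern. Every formal map $K\to X$ is homotopic, through formal maps, to an admissible PL map.*

*In particular, $K$ almost embeds in $X$ if and only if there is a formal map $K\to X$ for the pattern "disjoint".*

Let $P$ be a compact polyhedron. Define a *formal embedding of order $r$* in the same way, using the spaces $\widetilde P^k$ of all tuples of distinct points, $k\le r$. For $X=\mathbb R^4$ these formal embeddings model the stage $T_r\mathrm{Emb}(P,\mathbb R^4)$ of the Arone–Krushkal tower [AK]; see the end of §2. Recall that $P$ is *quasi-embeddable* in $X$ if for each $\varepsilon>0$ there is a map $P\to X$ whose point preimages have diameter less than $\varepsilon$.

**Corollary 1.3.** *A compact 2-polyhedron is quasi-embeddable in $X$ if and only if it has formal embeddings in $X$ of all orders.*

**Corollary 1.4.** *Let $A_1,\dots,A_n:S^2\to X$ be maps, and let $V_i=\{z\in(D^3)^n:|z_i|=1\}$. The $A_i$ are homotopic to maps with pairwise disjoint images if and only if the maps $z\mapsto A_i(z_i)$ are homotopic to maps $F_i:V_i\to X$ such that $F_i(z)\ne F_j(z)$ for all $i\neq j$ and $z\in V_i\cap V_j$.*

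**Remarks.** (a) The closest earlier work is by Arone and Krushkal [AK]. They introduced their tower as a source of necessary conditions. For 2-complexes in $\mathbb R^4$ they identified the obstruction coming from triples of points with an obstruction defined by Whitney disks, and they formulated conjectures on the higher stages. Main Theorem 1.2 shows that all the conditions together are sufficient for almost embeddability.

(b) In Corollary 1.3 one cannot replace "quasi-embeddable" by "embeddable", since these properties differ for 2-polyhedra in $\mathbb R^4$ [SSS98].

(c) Schneiderman and Teichner [ST14] characterized the situation of Corollary 1.4 by the existence of non-repeating Whitney towers, and obtained complete invariants in special cases. Corollary 1.4 is a criterion in terms of homotopy theory, valid for all $n$ and $X$.

**The Koschorke conjecture.**

A link $f=f_1\sqcup\dots\sqcup f_n:S^1\sqcup\dots\sqcup S^1\to\mathbb R^3$ defines a map
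$$\kappa(f)=f_1\times\dots\times f_n:(S^1)^n\to\widetilde{\mathbb R^3}{}^n .$$
A *link homotopy* is a homotopy through link maps [Mi54]. Koschorke conjectured that the homotopy class of $\kappa(f)$ determines $f$ up to link homotopy; see [Ko97, CKKS17].

**Main Theorem 1.5.** *For two PL links $f,g$ in $\mathbb R^3$ with $n$ components, the following are equivalent:*

*(1) $f$ and $g$ are link homotopic;*

*(2) $\alpha_\infty(f)=\alpha_\infty(g)$;*

*(3) $\kappa(f)$ and $\kappa(g)$ are homotopic.*

**Remarks.** (a) The new implication is $(3)\Rightarrow(1)$. To our knowledge it was established only for $n\le3$ [DG+13] and for links all of whose proper sublinks are link homotopically trivial [Ko97, CKS15]. An analogue for string links is proved in [CKKS17]. We do not use these results or the Habegger–Lin classification [HL90].

(b) Several ideas below are borrowed.

- Imposing Milnor's relations by finger moves goes back to [Ca86, FT95].
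- The decomposition of §3 is the usual decomposition into layers in embedding calculus. For its relation to Milnor's and Koschorke's invariants see [Mu11].
- Detecting geometric commutators by Samelson products in such layers is the method of Kosanović for knots [Ko24].

## 2. Main ideas

**Notation and conventions.**

A *weighted configuration* in $K$ is a formal sum $\xi=t_1x_1+\dots+t_rx_r$ with $(x_1,\dots,x_r)\in\widetilde K^r$, $t_i\in I$ and $r\ge0$. Terms of weight 0 may be erased. A point of weight 1 is called *heavy*.

A *$\perp$-set* is a possibly empty set $s$ of simplices, any two of which are related by $\perp$. Let $Q_s$ be the product of the cones over the simplices of $s$, with the weights as cone coordinates. Weighted configurations form a compact polyhedron
$$J(K)=\bigcup_s Q_s .$$
Thus a formal map continuously assigns a point $F(x,\xi)\in X$ to each $\xi\in J(K)$ and each heavy point $x$ of $\xi$. Different heavy points of $\xi$ get different values.

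Let $K_0\subset K$ be a subcomplex of dimension at most 1, and let $f_0:K_0\to\partial X$ be a PL embedding. A formal map is *relative* if $F(x,\xi)=f_0(x)$ whenever $x\in K_0$.

**Realization Theorem 2.1.** *For $\dim K\le2$, every relative formal map $K\to X$ is homotopic, through relative formal maps, to an admissible PL map.*

Main Theorem 1.2 is the case $K_0=\emptyset$. The image of a formal map is compact, so in the proof we may assume that $X$ is compact.

We call a PL map of a subcomplex $K'\supset K_0$ *generic* if it extends $f_0$, sends $K'-K_0$ to $\operatorname{Int}X$, and is injective except for finitely many transversal double points of open triangles.

**Lifting Lemma 2.2.** *(a) Let $J'\subset J(K)$ be a union of some of the $Q_s$. A homotopy of a relative formal map given over $J'$ extends over $J(K)$. The same holds for families parametrized by a compact polyhedron.*

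*(b) Let $(Z,Z_0)$ be a compact polyhedral pair and $V\subset\operatorname{Int}X$ an open set. Suppose we are given paths $p_u(x,\xi,z)\in X$, $u\in I$, depending continuously on $z\in Z$, on $\xi\in J(K)$ and on a heavy point $x$ of $\xi$. Assume that*

- *paths of different heavy points of $\xi$ never coincide at the same time;*
- *the non-constant paths lie in a compact subset of $V$;*
- *all the paths are constant for $z\in Z_0$.*

*Then there are isotopies $h_{\xi,z,u}$ of $X$, supported in $V$, continuous in $(\xi,z)$ and identical for $z\in Z_0$, such that $h_{\xi,z,u}\,p_0(x,\xi,z)=p_u(x,\xi,z)$.*

*Proof.* (a) Extend the homotopy to a homotopy $H_u$ which is fixed for $x\in K_0$, ignoring the inequalities. By compactness, the inequalities hold for all $u$ over a neighborhood of $J'$. Take $\beta:J(K)\to I$ supported in this neighborhood and equal to 1 on $J'$. Then $H_{\beta(\xi)u}$ is as required.

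(b) This is isotopy extension for finite sets, with parameters. To a point of weight close to 1 assign the path which it gets when its weight is raised to 1. By compactness, there is $\delta>0$ such that each moving point stays more than $2\delta$ away from $X-V$ and from the other points so obtained.

Subdividing the time interval, we may assume that all paths are much shorter than $\delta$. Push the $\delta$-ball about each starting point, using a bump function, so that its center follows the path. Damp the push to the identity as the weight decreases from 1. The non-trivial pushes have disjoint supports, so together they give $h$. ∎

**The formal complement.**

Let $f:L\to X$ be admissible and let $U\subset X$ be open. Put $C(U)=U-fL$. The **formal complement** is the space
$$\widehat C(U)=\{\varphi:J(L)\to U\ \mid\ \varphi(\xi)\ne f(x)\text{ for each heavy point }x\text{ of }\xi\}.$$
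It contains $C(U)$ as the subspace of constant maps. We write $C(U,f)$ and $\widehat C(U,f)$ when $f$ varies.

**Complement Theorem 2.3.** *Let $f:K'\to X$ be a generic admissible map, where $\dim K'\le 2$. Take all complements with respect to a subcomplex $L\subset K'$. Let*
$$\varphi:(D^q,S^{q-1})\to(\widehat C(X),C(X)),\qquad q\le2,$$
*be PL on the boundary. Then there are*

- *a homotopy $f_u$ of $f$ through admissible maps, fixed on the 1-skeleton, and*
- *a homotopy $\varphi_u:D^q\to\widehat C(X,f_u)$ of $\varphi$, fixed on $S^{q-1}$,*

*such that $\varphi_1D^q\subset C(X,f_1)$.*

*Proof of the Realization Theorem 2.1 modulo the Complement Theorem 2.3.* Start with $K_0$ and add simplices in order of increasing dimension. Suppose that over $J(K')$ the formal map $F$ is a generic admissible map $f$, and let $\sigma$ be the next simplex. By Lemma 2.2.a it suffices to deform $F$ over $J(K'\cup\sigma)$.

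Let $L\subset K'$ consist of all $\tau\perp\sigma$. The new configurations are $\xi+uy$, where $\xi\in J(L)$, $y\in\sigma$ and $u\in I$.

After a small homotopy fixed over $J(K')$, we have $F(x,\cdot)=f(x)$ for $x\in K'$ close to $K_0$, and $F(x,\cdot)\in\operatorname{Int}X$ for $x\in K'-K_0$. For heavy points $x$ of $\xi\in J(L)$ consider the paths
$$p_u(x,\xi,y)=F(x,\xi+uy).$$
They start at $f(x)$ and are constant for $y\in\partial\sigma$. Lemma 2.2.b gives isotopies $h_{\xi,y,u}$. Deform $F$ by the formula
$$h_{\xi,y,vu}\,h_{\xi,y,u}^{-1}\,F(\,\cdot\,,\xi+uy),\qquad v\text{ decreasing from }1\text{ to }0 .$$
This homotopy is fixed over $J(K')$. At its end we have $F(x,\cdot)=f(x)$ for all $x\in K'$.

A formal map with this last property is the same thing as $f$ together with a map
$$\varphi:\sigma\to\widehat C(X),\qquad \varphi(y)(\xi)=F(y,\xi+y),$$
equal to $f$ on $\partial\sigma$. Hence the pair $(f_u,\varphi_u)$ given by the Complement Theorem is a homotopy from $F$ to an admissible map of $K'\cup\sigma$. A further small homotopy makes this map generic. ∎

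**Coherence is automatic for links.**

Let $N$ be a disjoint union of $n$ triangulated circles, with the pattern "in different components".

**Coherence Lemma 2.4.** *If $\kappa(f)\simeq\kappa(g)$ for PL links $f,g:N\to\mathbb R^3$, then $f$ and $g$ are homotopic through formal maps.*

*Proof.* For $0\le k\le n$, let $\mathcal X_k$ be the space of tuples of maps
$$F_i:\{z\in(D^2)^k\times(S^1)^{n-k}:|z_i|=1\}\to\mathbb R^3,\qquad i=1,\dots,n,$$
such that $F_i(z)\ne F_j(z)$ whenever $i\ne j$ and both are defined. Then $\mathcal X_0$ is the space of maps $(S^1)^n\to\widetilde{\mathbb R^3}{}^n$. Since $J(N)=(D^2)^n$, the space $\mathcal X_n$ is the space of formal maps.

A link gives the point $F_i(z)=f_i(z_i)$ of each $\mathcal X_k$. It suffices to prove that if $f$ and $g$ are joined by a path in $\mathcal X_{k-1}$, then they are joined by a path in $\mathcal X_k$.

Let $P=(D^2)^{k-1}\times(S^1)^{n-k}$ be the product of all the factors except the $k$-th. Let $B$ be the space of tuples $(F_i)_{i\ne k}$ as above, but defined on the corresponding subsets of $P$. Let $E$ be the space of such tuples together with a map $F_k:P\to\mathbb R^3$ which differs from each other $F_i$ at every point of the domain of $F_i$. The forgetful map $p:E\to B$ has a section: take for $F_k$ the constant map to the point $(1+\max_{i,z}|F_i(z)|,\,0,\,0)$.

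Regard $z_k$ as a parameter. Then $\mathcal X_{k-1}$ is the space of loops $a:S^1\to E$. The space $\mathcal X_k$ consists of such loops together with an extension of $pa$ over $D^2$.

The loop corresponding to $f$ lies in a path component of $E$ which meets the section. Indeed, a point of the $k$-th circle can be moved far away in the complement of the other circles. Take a base point of this component on the section.

Then $p_*:\pi_2E\to\pi_2B$ is surjective. Hence the boundary map $\pi_2(p)\to\pi_1E$ from the relative homotopy group is injective. This map is equivariant under $\pi_1E$, so it is also injective on orbits. These orbits are the path components of $\mathcal X_k$ and of $\mathcal X_{k-1}$ lying over our component of $E$. ∎

*Proof of Main Theorem 1.5.* $(1)\Rightarrow(2)$. Link homotopic links differ by isotopies and by crossing changes of a component with itself. The self-intersection set of such a change lies in an arc of $N$. A homotopy whose self-intersections lie in a fixed ball of the source preserves $\alpha_\infty$ [Sk06, §4, Invariance Lemma].

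$(2)\Rightarrow(3)$. The torus $(S^1)^n$ is a component of the space of $n$-tuples of distinct points of $N$.

$(3)\Rightarrow(1)$. Take a formal homotopy $F_u$ from $f$ to $g$ given by Lemma 2.4. Give $N\times I$ the pattern "in different components". For $\xi\in J(N\times I)$, let $\bar\xi\in J(N)$ be its projection. Put
$$G((x,u),\xi)=(F_u(x,\bar\xi),\,u)\in\mathbb R^3\times I.$$
Heavy points on different levels have different last coordinates. Heavy points on the same level $u$ are separated by $F_u$. So $G$ is a formal map relative to $f\times0\sqcup g\times1$.

By the Realization Theorem, $f$ and $g$ cobound $n$ pairwise disjoint singular annuli in $\mathbb R^3\times I$. Such links are link homotopic by the theorem of Giffen and Goldsmith [Gi79, Go79]; see also [KT97]. ∎

**Proofs of the corollaries.**

*Proof of Corollary 1.4.* For the disjoint union of $n$ spheres with the pattern "in different components" we have $J=(D^3)^n$. So the tuples $(F_i)$ are exactly the formal maps. Apply Main Theorem 1.2. The converse is clear. ∎

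*Proof of Corollary 1.3.* Suppose that there are formal embeddings of all orders. Take a triangulation $K$ of $P$ with simplices of diameter less than $\varepsilon/2$, and give it the pattern "disjoint". The space $\widetilde K^r$ is empty if $r$ exceeds the number of vertices. So a formal embedding of large order restricts to a formal map of $K$. Main Theorem 1.2 gives an almost embedding, and its point preimages have diameter less than $\varepsilon$.

Conversely, fix $r$ and embed $P$ piecewise linearly in a Euclidean space. Let $\widetilde P^k_\varepsilon$ consist of the tuples with all mutual distances at least $\varepsilon$. The minimal distance is a semialgebraic function on $\widetilde P^k/S_k$, so it is a trivial fibration over some interval $(0,\varepsilon_0)$ [Ha80]. Hence for small $\varepsilon$ and all $k\le r$, the space $\widetilde P^k_\varepsilon$ is an equivariant strong deformation retract of $\widetilde P^k$.

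A map $P\to X$ with point preimages of diameter less than $\varepsilon$ gives a formal embedding over these retracts. We extend it by induction on $k$.

Let $Y^k$ be the space of tuples of maps $F_i:\{t\in I^k:t_i=1\}\to X$, $i=1,\dots,k$, any two of which differ at each point of their common domain. The $k$-th term of a formal embedding is an equivariant map $\widetilde P^k\to Y^k$. Its restriction to the union of the faces $t_j=0$ is prescribed by the previous terms. Restriction to this union is a Serre fibration, by the proof of Lemma 2.2.a. Since $S_k$ acts freely on $\widetilde P^k$, the map given over the deformation retract extends. ∎

(The inclusion $\widetilde X^k\to Y^k$ of the constant tuples is a homotopy equivalence. So $Y^\bullet$ is a fibrant replacement of the diagram of configuration spaces and projections. This identifies formal embeddings with the derived natural transformations used in [AK].)

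## 3. Layers of the formal complement

Fix an admissible PL map $f:L\to X$, a connected open set $U\subset\operatorname{Int}X$ and a base point $*\in C(U)$. Assume that

$(\star)$ for each simplex $\tau$ of $L$, the set $O_\tau=\operatorname{Int}\tau\cap f^{-1}U$ is empty or is an open ball of dimension $\dim\tau$.

Order the $\perp$-sets by cardinality, then by total dimension, and then arbitrarily. Adding the cells $Q_s$ in this order filters $J(L)$. By the proof of Lemma 2.2.a, restriction of maps gives a finite tower of Serre fibrations with top space $\widehat C(U)$.

Its fibers over the constant map $*$ are the *layers* $\Lambda_s(U)$. We have $\Lambda_\emptyset(U)=U$. For $s=\{\tau_1,\dots,\tau_r\}$ put $d_i=\dim\tau_i$ and $d=\sum d_i$. Then $\Lambda_s(U)$ is the space of maps $\varphi:\prod\tau_i\times I^r\to U$ such that

- $\varphi(x,t)=*$ if $t_i=0$ or $x_i\in\partial\tau_i$ for some $i$;
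- $\varphi(x,t)\ne f(x_i)$ if $t_i=1$.

For a pointed space $Z$ with pointed subspaces $Z_1,\dots,Z_r$, let $A(Z;Z_1,\dots,Z_r)$ be the space of maps $I^r\to Z$ which send each face $t_i=0$ to $*$ and each face $t_i=1$ to $Z_i$. This is the total homotopy fiber of the cube formed by the intersections of the $Z_i$. We need two cases.

- For distinct points $p_1,\dots,p_r\in U$, put $A_r(U)=A(U;U-p_1,\dots,U-p_r)$.
- For a connected pointed space $W$ and pointed spaces $P_i$, let $Z$ be the wedge of $W$ and the cones over the $\Sigma P_i$. Let $Z_i$ be obtained by replacing the $i$-th cone with its base. Denote the resulting space by $A(W\,|\,P_1,\dots,P_r)$.

Fix an ordering of $r$ letters. Let $\omega$ range over the $(r-1)!$ basic commutators that contain each letter exactly once. Iterated Samelson products give maps
$$w_\omega:\ \Sigma\big((\Omega W)^r_+\wedge P_1\wedge\dots\wedge P_r\big)\to A(W\,|\,P_1,\dots,P_r),$$
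natural in $W$ and in the $P_i$.

Explicitly, model $\Omega(W\vee\bigvee\Sigma P_i)$ by the free product of the loop group of $W$ and the free simplicial groups on the $P_i$. Then $\Omega A$ is the intersection of the kernels of the $r$ retractions, each of which kills one $P_i$. The adjoint of $w_\omega$ is
$$(g_1,\dots,g_r,a_1,\dots,a_r)\mapsto\omega(g_1a_1g_1^{-1},\dots,g_ra_rg_r^{-1}).$$

**Layer Lemma 3.1.** *Let $r\ge1$.*

*(a) If some $O_{\tau_i}$ is empty, then $\Lambda_s(U)$ is contractible.*

*(b) Otherwise $\Lambda_s(U)$ is weakly equivalent to $\Omega^dA_r(U)$.*

*(c) The space $A_r(U)$ is $2r$-connected. If $U$ is non-compact, then the maps $w_\omega$ with $P_i=S^2$ induce isomorphisms*
$$\bigoplus_\omega\pi^S_k\big((\Omega U)^r_+\big)\cong\pi_{2r+1+k}A_r(U)\qquad\text{for }k=0,1.$$

These identifications depend on points $p_i\in fO_{\tau_i}$, on paths to them from $*$, and on local orientations. Once these are chosen, the identifications are natural for inclusions of open sets.

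*Proof.* (a) The condition at $t_i=1$ is vacuous, so we can shrink the argument $t_i$ to 0.

(b) Take a compact family in $\Lambda_s(U)$. Consider those $x_i$ for which $\varphi(x,t)=f(x_i)$ for some member $\varphi$ and some values of the other coordinates. They form a compact subset of $O_{\tau_i}$. Let $\beta_i$ be a bump function with compact support in $O_{\tau_i}$ and equal to 1 on this subset. Deform the argument $t_i$ linearly to $\beta_i(x_i)t_i$.

This shows that $\Lambda_s(U)$ is weakly equivalent to the space of compactly supported sections of a bundle over $\prod O_{\tau_i}\cong\mathbb R^d$. The fiber over $x$ is $A_r(U)$, formed using the distinct points $f(x_i)$. Isotopy extension trivializes this bundle.

(c) The cube of complements of subsets of $\{p_1,\dots,p_r\}$ is strongly cocartesian, and its edges are 3-connected. By the higher Blakers–Massey theorem [Gw92, Theorem 2.3], its total fiber is $2r$-connected.

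If $U$ is non-compact, then deleting a point amounts to adding a wedge summand $S^3$. Hence $A_r(U)\simeq A(U\,|\,S^2,\dots,S^2)$. The homotopy fiber of $U\vee\bigvee S^3\to U$ is $\bigvee\Sigma^3(\Omega U_+)$.

By the Hilton–Milnor theorem [Mi72], $\Omega A_r(U)$ is the weak product, over the basic commutators containing every letter, of the spaces $\Omega\Sigma$ of the corresponding smash products of copies of $\Sigma^2(\Omega U_+)$. Commutators with a repeated letter contribute to $\pi_jA_r(U)$ only for $j\ge2r+3$. Each of the others contributes $\pi_j\Sigma^{2r+1}((\Omega U)^r_+)$, which is stable for $j\le2r+2$.

For naturality, use $W=U-\{p_1,\dots,p_r\}$ in the definition of $w_\omega$. This does not change the groups on the left, because $W\to U$ is 3-connected. ∎

In particular, all layers are connected. For $s\ne\emptyset$ there are three cases.

- If $s$ consists of triangles, then $\pi_1\Lambda_s$ and $\pi_2\Lambda_s$ correspond to $k=0$ and $k=1$.
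- If $s$ consists of one edge and some triangles, then $\pi_1\Lambda_s=0$, and $\pi_2\Lambda_s$ corresponds to $k=0$.
- All other layers are 2-connected.

We use the following consequence of the exact sequences of fibrations.

**Tower Principle.** *Let $Y=Y_N\to\dots\to Y_0=*$ be a tower of pointed fibrations, and let $H\subset\pi_jY$ be a subgroup. Suppose that for each $k$, the group $\pi_j$ of the fiber of $Y_k\to Y_{k-1}$ is generated by projections of classes in the fiber of $Y\to Y_{k-1}$ whose images in $\pi_jY$ lie in $H$. Then $H\to\pi_jY_k$ is surjective for all $k$.*

The same holds for relative groups $\pi_2$, by passing to homotopy fibers.

## 4. Geometric brackets

Let $\tau$ be a maximal simplex of $L$. A **probe** for $\tau$ consists of

- an open 4-ball $B\subset U$ such that $L\cap f^{-1}B$ is an open ball in $\operatorname{Int}\tau$;
- a whisker in $C(U)$ joining $B$ to $*$, whose union with $B$ we denote by $B^+$;
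- a pointed map $\gamma:(D^{n+1},S^n)\to(B^+,B^+-fL)$.

Take a closed ball $D\subset L\cap f^{-1}B$ whose interior contains $L\cap f^{-1}\gamma D^{n+1}$. The Gauss map $(z,x)\mapsto\gamma(z)-f(x)$ does not vanish on $\partial(D^{n+1}\times D)$. So it defines a class
$$\operatorname{lk}\gamma\in\pi_{n+\dim\tau}(S^3).$$

We use three kinds of probes.

| Probe | $n$ | $\operatorname{lk}\gamma$ |
|---|---|---|
| meridian disk of a triangle | 1 | a generator of $\pi_3(S^3)$ |
| meridian ball of a maximal edge | 2 | a generator of $\pi_3(S^3)$ |
| Fenn–Rolfsen probe of a triangle | 2 | the generator $\eta$ of $\pi_4(S^3)$ |

The first two exist in arbitrarily small balls around generic points.

The third exists after a local homotopy of $f$. Fenn and Rolfsen [FR86] constructed a link map $S^2\sqcup S^2\to\mathbb R^4$ whose Gauss class in $\pi_4(S^3)$ is non-zero. Take a small ball $B$ meeting $fL$ in a flat disk of $f\tau$, and put this link map in $B$ away from the disk. Join the disk to the first sphere by a tube missing the second sphere. This changes $f$ by a homotopy inside $B$, and the homotopy is admissible because only $\tau$ is involved. Let $\gamma$ be a null-homotopy of the second sphere in $B$.

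In all three cases $\operatorname{lk}\gamma$ is a suspension.

**Bracket Lemma 4.1.** *Let $U$ be non-compact. Let $s=\{\tau_1,\dots,\tau_r\}$ be a non-empty $\perp$-set of maximal simplices, with probes $\gamma_i:D^{n_i+1}\to B_i^+$ of the above kinds in disjoint balls. Let $W\subset C(U)$ be a connected subspace containing $*$ and missing these balls. Put*
$$\Gamma=\mathrm{incl}\vee\bigvee\gamma_i:\ W\vee\bigvee D^{n_i+1}\to U .$$
*Then there is a map*
$$e:A(W\,|\,S^{n_1-1},\dots,S^{n_r-1})\to\widehat C(U),$$
*natural in $(U,W)$, with the following properties.*

*(geometricity) The map $e$ is naturally homotopic to the map $g\mapsto\Gamma g(1,\dots,1)$, which has values in $C(U)$.*

*(support) The map $e(g)$ equals $*$ on $Q_{s'}$ unless $s'\supset s$. So restriction to $Q_s$ gives a map $e_s$ to $\Lambda_s(U)$.*

*(value) Under the identifications of Lemma 3.1, the composition $e_sw_\omega$ is the map to the summand $\omega$ induced by $\Omega W\to\Omega U$, multiplied by $\pm\operatorname{lk}\gamma_1\cdots\operatorname{lk}\gamma_r$.*

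*Proof.* Take bump functions $\beta_i:L\to I$ supported in $D_i$ and equal to 1 on $D_i$ outside a thin collar of $\partial D_i$. For $\xi=\sum t_jx_j$ put
$$b_i(\xi)=\sum_jt_j\beta_i(x_j).$$
At most one term of this sum is non-zero. Define
$$e(g)(\xi)=\Gamma g\big(b_1(\xi),\dots,b_r(\xi)\big).$$

Let $x$ be a heavy point of $\xi$. If $f(x)$ lies in the image of $\Gamma$, then it lies in the image of exactly one $\gamma_i$, and $\beta_i(x)=1$. Then $b_i(\xi)=1$, so the value of $g$ is outside the interior of the $i$-th disk. In every case $e(g)(\xi)\ne f(x)$.

The same argument works while all the $b_i$ are increased linearly to 1. This proves geometricity. The support property holds because $g=*$ when some argument is zero.

To find the value, choose homeomorphisms $h_{x_i}$, $x_i\in D_i$, which are supported in $B_i$, depend continuously on $x_i$, and take $f(x_i)$ to $p_i$. They trivialize the bundle from the proof of Lemma 3.1.b over $\prod D_i$. In this trivialization $e_s(g)$ becomes
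$$(x,t)\mapsto\Big(\mathrm{incl}\vee\bigvee h_{x_i}\gamma_i\Big)\,g\big(\beta_1(x_1)t_1,\dots,\beta_r(x_r)t_r\big).\tag{4.1}$$

The family $h_{x_i}\gamma_i$ is a map
$$\big(D_i\times D^{n_i+1},\,\partial,\,D_i\times *\big)\to(B_i^+,\,B_i^+-p_i,\,*),$$
classified by $\pm\operatorname{lk}\gamma_i$. A homotopy of this map induces a homotopy of (4.1), provided the collars are thin enough.

Since $\operatorname{lk}\gamma_i$ is a suspension, we may replace $h_{x_i}\gamma_i$ by the cone over $\Sigma a_{x_i}$. Here $a_{x_i}:S^{n_i-1}\to S^2$ is a family of pointed maps which are constant for $x_i$ in the collar. This family defines a desuspension
$$a_i:S^{d_i}\wedge S^{n_i-1}\to S^2$$
of $\pm\operatorname{lk}\gamma_i$.

Away from the collars, (4.1) is now the result of applying the functor $A(W\,|\,\cdot,\dots,\cdot)$ to the maps $a_{x_i}$. On the collars it is the canonical contraction of this functor when one argument is a point. Hence (4.1) is the usual assembly map
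$$S^d\wedge A(W\,|\,S^{n_1-1},\dots,S^{n_r-1})\to A(W\,|\,S^2,\dots,S^2)$$
associated with the $a_i$, followed by the map to $A_r(U)$.

Assembly commutes with the natural transformation $w_\omega$. On the source of $w_\omega$ it is the smash product of the identity with $a_1\wedge\dots\wedge a_r$. This proves the value property. ∎

If all the probes are meridian disks with boundaries $m_i$, then on fundamental groups $e\,w_\omega$ gives the loops $\omega(g_1m_1g_1^{-1},\dots,g_rm_rg_r^{-1})$. We call them *basic commutators of type $s$*. Let each $g_i$ run over representatives of the elements of $\pi_1U$. By Lemmas 3.1 and 4.1, the resulting loops project to a basis of the free abelian group $\pi_1\Lambda_s(U)$.

## 5. Proof of the Complement Theorem 2.3

Pushing along a collar, we may assume that $\varphi$ has values in $\widehat C(\operatorname{Int}X)$, apart from a collar of $S^{q-1}$ mapped to $C(X)$. From now on we write $X$ for $\operatorname{Int}X$.

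We may also assume that $X$ is non-compact. Indeed, delete a generic point $z$. The fiber of $A_r(X-z)\to A_r(X)$ is $A_{r+1}(X)$. So by Lemma 3.1 the map $\widehat C(X-z)\to\widehat C(X)$ is 3-connected on each layer, and hence 3-connected.

Put $C=C(X)$ and $X_1=X-fL^{(1)}$, where $L^{(1)}$ is the 1-skeleton. Both $X$ and $X_1$ satisfy $(\star)$, and $C(X_1)=C$.

**Removing the edges.**

**Edge Lemma 5.1.** *The inclusion $\widehat C(X_1)\to\widehat C(X)$ is 2-connected.*

*Proof.* Filter $J(L)$ more coarsely, according to the set $s$ of triangles whose interiors contain a point of the configuration. Let $M$ be the graph formed by the vertices and edges of $L$ which are related by $\perp$ to every triangle of $s$.

The corresponding fiber $G_s(U)$ consists of maps defined on $Q_s\times J(M)$. It has layers $\Lambda_{s\cup s'}(U)$, where $s'$ runs over the $\perp$-sets of $M$. It suffices to show that $G_s(X_1)\to G_s(X)$ is 2-connected for every $s$, including $s=\emptyset$.

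By Lemma 3.1.a we have $G_s(X_1)\simeq\Lambda_s(X_1)$. The map $X_1\to X$ is 2-connected by general position. By Lemma 3.1.c, so is $\Lambda_s(X_1)\to\Lambda_s(X)$.

The other layers of $G_s(X)$ are simply connected. Their $\pi_2$ vanishes unless $s'$ is a single edge $\rho$. So it remains to check the hypothesis of the Tower Principle for the layers $\Lambda_{s\cup\{\rho\}}(X)$, taking for $H$ the image of $\pi_2G_s(X_1)$.

The edge $\rho$ is a maximal simplex of the subcomplex $L'$ formed by $M$ and the triangles of $s$. Apply the Bracket Lemma to $L'$. Use meridian probes and a graph $W\subset C$ carrying $\pi_1X$.

Restricting $e$ to $Q_s\times J(M)$, we get classes in $\pi_2G_s(X)$ which are trivial on the earlier layers and project to generators of $\pi_2\Lambda_{s\cup\{\rho\}}(X)$.

In the formula for $e$, increase only the function $b_i$ corresponding to $\rho$ to 1. This is a homotopy in $G_s(X)$. At its end all values lie in the union of $W$, the whiskers, the meridian sphere of $\rho$ and the meridian disks of the triangles. This union lies in $X_1$. So our classes belong to $H$. ∎

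**Localization to a handlebody.**

For each triangle $\tau$ of $L$, take a small ball meeting $fK'$ in a flat disk of $f\tau$. Join these balls to $*$ by arcs, and add finitely many loops at $*$ which generate $\pi_1C$. Choose the arcs and loops in general position, missing $fK'$.

Let $U_0\subset X_1$ be a thin open regular neighborhood of the union. It is an open 1-handlebody satisfying $(\star)$, and it meets $fK'$ only in the flat disks. Put $C_0=C(U_0)$. Then
$$\pi_1C_0=\pi_1U_0*\big\langle m_\tau:\tau\text{ a triangle of }L\big\rangle,$$
where the meridians $m_\tau$ freely generate the second factor. The map $\pi_1C_0\to\pi_1C$ is surjective.

**Localization Lemma 5.2.** *The following maps are surjective:*
$$\pi_1C\to\pi_1\widehat C(X_1)\qquad\text{and}\qquad\pi_2(C,C_0)\to\pi_2\big(\widehat C(X_1),\widehat C(U_0)\big).$$

*Proof.* For both $X_1$ and $U_0$, only $\perp$-sets of triangles give non-contractible layers. The map $\pi_1C\to\pi_1X_1$ is surjective. So the first assertion follows from the Tower Principle and the last paragraph of §4.

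For the second assertion we first treat the layer $s=\emptyset$. That is, we show that
$$\pi_2(C,C_0)\to\pi_2(X_1,U_0)\quad\text{is surjective.}\tag{5.1}$$

Take a disk in $X_1$ with boundary in $U_0$, transversal to $fL$. Slide each intersection point into $U_0$ along an arc in the corresponding triangle, avoiding the double points. Now small subdisks around the intersection points are mapped to $U_0$.

Join these subdisks to the boundary by disjoint arcs in the domain. The images of the arcs are paths in $C$ with ends in $C_0$, so we can deform them into $C_0$ within $C$. After cutting out the subdisks and the arcs, we are left with a disk in $(C,C_0)$ representing the original class. This proves (5.1).

Now let $s$ consist of $r\ge1$ triangles. By Lemma 3.1 and the five lemma,
$$\pi_2\big(\Lambda_s(X_1),\Lambda_s(U_0)\big)\cong\bigoplus_\omega\pi_1^S\big((\Omega X_1)^r,(\Omega U_0)^r\big).$$
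The pair on the right is 0-connected. So each summand is a relative first homology group, and is generated by paths in $(\Omega X_1)^r$ with ends in $(\Omega U_0)^r$.

Apply (5.1) and the surjectivity of $\pi_1C_0\to\pi_1U_0$ to each coordinate. We see that every such path is homotopic to a path in $(\Omega C)^r$ with ends in $(\Omega C_0)^r$.

Given a path of the latter kind, choose meridian probes in $U_0$ whose balls miss its image. Let $W$ and $W_0$ be $C$ and $C_0$ with these balls removed. Applying $w_\omega$ to the path gives a relative 2-dimensional class of the pair
$$\big(A(W\,|\,S^0,\dots,S^0),\ A(W_0\,|\,S^0,\dots,S^0)\big).$$
Now apply $e$. The resulting class comes from $\pi_2(C,C_0)$ by geometricity. It is trivial on the earlier layers by the support property. It projects to the given generator by the value property. The Tower Principle completes the proof. ∎

**The formal complement in the handlebody.**

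Consider an admissible homotopy $f_u$ of $f$ which moves points only inside a compact subset of an open set $V\subset U_0$. By Lemma 2.2.b, the formula
$$\varphi(\xi)\mapsto h_{\xi,u}\varphi(\xi)$$
identifies $\widehat C(U_0,f)$ with $\widehat C(U_0,f_u)$, together with their towers. It fixes the constant maps with values outside $V$. We call this identification *transport*.

We also recall the effect of a finger move [Ca86, Lecture I]. Take triangles $a,b$ of $L$, possibly equal, and an element $g\in\pi_1C_0$. Push $fa$ along an arc in $U_0$ corresponding to $g$ until it crosses $fb$. This creates two double points of $a$ with $b$ and no others. In the new complement the loop
$$[m_a,\,gm_bg^{-1}]\tag{5.2}$$
is null-homotopic, because the two meridians lie on the Clifford torus of a new double point. If $a\not\perp b$, the move is an admissible homotopy.

Let $R\subset\pi_1C_0$ be the normal subgroup generated by all the elements (5.2) with $a\not\perp b$.

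**Handlebody Lemma 5.3.** *(a) Let $f_1$ be obtained from $f$ by a homotopy as above. Suppose that each triangle of $L$ has a Fenn–Rolfsen probe for $f_1$ in $U_0$. Then the map $\pi_2C(U_0,f_1)\to\pi_2\widehat C(U_0,f_1)$ is surjective.*

*(b) The kernel of $\pi_1C_0\to\pi_1\widehat C(U_0)$ is $R$.*

*Proof.* (a) The handlebody $U_0$ is aspherical, so $\pi_2\Lambda_\emptyset=0$. For a $\perp$-set $s$ of $r$ triangles, Lemma 3.1 shows that $\pi_2\Lambda_s(U_0)$ is generated by the classes $\eta\cdot(g_1,\dots,g_r)$, $g_i\in\pi_1U_0$, in the summands $\omega$.

Apply the Bracket Lemma with a Fenn–Rolfsen probe for one triangle of $s$ and meridian probes for the others. It realizes these classes by spheres in $C(U_0,f_1)$. Now use the Tower Principle.

(b) The proof of (a) also shows that $\pi_2\widehat C(U_0,f_1)$ surjects onto $\pi_2$ of each stage of the tower. By transport, the same holds for $f$. Hence *$\pi_1$ of each layer injects into $\pi_1$ of the corresponding stage.*

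Each generator of $R$ dies after a finger move. So by transport $R$ lies in the kernel.

Conversely, let $\lambda$ be in the kernel. It is trivial in $\pi_1U_0$. So its class modulo $R$ lies in the subgroup $G\subset\pi_1C_0/R$ generated by the elements $gm_\tau g^{-1}$, $g\in\pi_1U_0$.

If $a\not\perp b$, then the normal closures of $m_a$ and $m_b$ commute modulo $R$. Hence an iterated commutator of our generators is trivial unless its letters belong to distinct triangles forming a $\perp$-set. In particular, $G$ is nilpotent. By the Jacobi identity, its $r$-th lower central quotient is generated by the basic commutators of types $s$ with $|s|=r$.

So modulo $R$ we can write
$$\lambda=\prod_s\lambda_s,$$
with the $\perp$-sets $s$ in the order of §3. Here $\lambda_s$ is a product of powers of distinct basic commutators of type $s$.

Suppose that some exponent is non-zero, and take the first $s$ for which this happens. By the support property, the later factors are trivial in the stage of the tower corresponding to $s$. So the image of $\lambda$ in this stage is that of $\lambda_s$.

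By §4, $\lambda_s$ is a non-zero element of $\pi_1\Lambda_s(U_0)$, and this group injects into $\pi_1$ of the stage. This contradicts the choice of $\lambda$. Therefore $\lambda\in R$. ∎

**Completion of the proof.**

By the Edge Lemma we may assume that $\varphi$ has values in $\widehat C(X_1)$. This space and $C$ are connected. So for $q\le1$ the theorem follows from the first assertion of the Localization Lemma, with $f_u=f$.

Let $q=2$. After a homotopy of the boundary loop in $C$, which we absorb in a collar, $\varphi$ represents an element of $\pi_2(\widehat C(X_1),C_0)$. Apply the Localization Lemma and the exact sequence of the triple
$$C_0\subset\widehat C(U_0)\subset\widehat C(X_1).$$
They show that this element is the product of a class from $\pi_2(C,C_0)$ and a class from $\pi_2(\widehat C(U_0),C_0)$.

So after a homotopy fixed on $S^1$, there is a subdisk $D'\subset D^2$ such that

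- outside $\operatorname{Int}D'$, the map $\varphi$ is a PL map to $C$;
- $\varphi D'\subset\widehat C(U_0)$.

Call the first of these pieces the *outer part*. The loop $\lambda=\varphi|_{\partial D'}$ lies in $C_0$. By Lemma 5.3.b, it is a product of conjugates of finitely many elements (5.2) with $a\not\perp b$ and their inverses.

Perform the corresponding finger moves. By general position we can choose their arcs disjoint from each other, from the outer part, and from a homotopy in $C_0$ between $\lambda$ and this product. After the moves, $\lambda$ bounds a singular disk $\Delta$ in the actual complement in $U_0$.

Next, create a Fenn–Rolfsen probe for each triangle of $L$, in small balls of $U_0$ missing $\Delta$ and the outer part.

All these moves form an admissible homotopy $f_u$ of $K'$, fixed on the 1-skeleton. Transport $\varphi|_{D'}$ along it, keeping the outer part fixed.

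The transported disk and $\Delta$ form a sphere in $\widehat C(U_0,f_1)$. By Lemma 5.3.a its class is represented by a sphere in $C(U_0,f_1)$. Adding this sphere to $\Delta$, we get a disk in $C(U_0,f_1)$ which is homotopic, relative to the boundary, to the transported disk. Together with the outer part it gives the required map $\varphi_1$. ∎

## Appendix: Remarks and open problems

(1) Main Theorem 1.2 gives existence in dimension four, not uniqueness. There are infinitely many link homotopy classes of link maps $S^2\sqcup S^2\to\mathbb R^4$ [Ki88], but only two homotopy classes of formal link maps.

(2) Let $Y$ be any 3-manifold. The construction in the proof of Main Theorem 1.5 applies to link maps $f,g$ of any graph into $Y$. It shows that if $f$ and $g$ are embeddings which are homotopic through formal maps, then they cobound a link map into $Y\times I$.

(3) We do not compare the obstructions of [AK] with the intersection invariants of Whitney towers order by order. It would be interesting to obtain such a comparison from the Bracket Lemma.

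(4) Is there an analogue of the Coherence Lemma for Corollary 1.4? That is, for $X$ with non-empty boundary, does it suffice to deform $A_1\times\dots\times A_n$ into $\widetilde X^n$?
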